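\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\K}{\mathcal K}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Differentiation of measures without BCP]{Differentiation of measures on doubling spaces without the Besicovitch Covering Property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Besicovitch's differentiation theorem for arbitrary measures fails on every sub-Riemannian manifold, and for every homogeneous distance on a stratified group of step at least $3$. We prove that it holds on every doubling metric space, at almost every point, outside a set of radii of finite logarithmic measure, and we prove the corresponding Vitali covering theorem. No radius has to be removed if balls are replaced by Dini continuous kernels, radial or not. In particular, every graded group carries left-invariant homogeneous averages that differentiate all Radon measures, and so does the heat semigroup of any stratified group. These results are sharp. On sub-Riemannian manifolds we determine exactly which decreasing, compactly supported radial kernels differentiate all measures, and which gauges bound the exceptional radii. We also show that a complete separable metric space satisfies our conclusions for all biLipschitz equivalent distances if and only if it is a countable union of doubling sets.
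\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

In $\R^n$, any Radon measure can be differentiated with respect to any other by comparing the masses they give to small concentric balls. Besicovitch deduced this, together with a Vitali covering theorem valid for all measures, from the covering property that bears his name (BCP), see \cite{Bes} and \cite[2.8, 2.9]{Fed}. Since nothing is assumed about the measure, these results underlie most blow-up arguments in geometric measure theory.

They rarely survive in non-commutative geometries. In the Heisenberg groups, BCP fails for the Kor\'anyi distance \cite{SW,KR} and for the sub-Riemannian distance \cite{Rig}. Le Donne and Rigot found other homogeneous distances for which it holds \cite{LR1}, and then settled the question on graded groups \cite{LR}. In particular, they proved that step at most $2$ is necessary and sufficient for a stratified group to carry a homogeneous distance with BCP. Using a criterion of Preiss \cite{Pre}, they showed that the differentiation theorem itself fails in higher step, and also on every sub-Riemannian manifold. This left unanswered the problem behind these works: how can an arbitrary measure on such a space be differentiated by means of the geometry of the space?

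In this paper we give an answer that is valid in all doubling metric spaces and is optimal on sub-Riemannian manifolds. One may keep the balls and ignore a very small set of radii, see Theorem~\ref{thm:balls}. Alternatively, one may keep all radii and smooth the edge of the balls very slightly, see Theorem~\ref{thm:kernels}.

We first fix some terminology. Balls $B(x,r)$ are closed. A subset $A$ of a metric space $(X,d)$ is \emph{doubling}, with constants $D\geq1$ and $Q\geq 0$, if for all $r>0$ and $R\geq1$, each ball of radius $Rr$ contains at most $DR^Q$ points of $A$ with mutual distances greater than $r$. We call $X$ \emph{$\sigma$-doubling} if it is a countable union of doubling sets. Homogeneous groups and sub-Riemannian manifolds are $\sigma$-doubling. No doubling condition is imposed on the measures to be differentiated. The \emph{logarithmic measure} of a Borel set $E\subset(0,\infty)$ is $\int_{E\cap(0,1)}dr/r$.

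\begin{theorem}\label{thm:balls}
Let $X$ be a $\sigma$-doubling metric space and let $\mu$ be a locally finite Borel measure on $X$.
\begin{enumerate}
\item[(i)] Let $A\subset X$ and let $\mathcal B$ be a family of balls. Assume that, for each $x\in A$, the set $\{r;\ B(x,r)\in\mathcal B\}$ contains a Borel set of infinite logarithmic measure. Then a countable disjoint subfamily of $\mathcal B$ covers $\mu$-almost all of $A$.
\item[(ii)] Let $f\in L^1_{\rm loc}(\mu)$. For $\mu$-a.e.\ $x$ there is a Borel set $E_x$ of finite logarithmic measure such that
\[
\lim_{r\to0,\ r\notin E_x}\ \frac1{\mu(B(x,r))}\int_{B(x,r)}|f-f(x)|\,d\mu=0 .
\]
\end{enumerate}
\end{theorem}

The exceptional sets are so small that a single sequence of radii serves for almost all points.

\begin{corollary}\label{cor:sequence}
Let $X$, $\mu$ and $f$ be as above. For Lebesgue almost every $t\in[1,2]$, the averages of $|f-f(x)|$ over the balls $B(x,t2^{-n})$ tend to $0$ for $\mu$-a.e.\ $x$.
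\end{corollary}

We turn to kernels. A \emph{modulus} is a nondecreasing function $\omega:[0,\infty)\to[0,1]$. It is \emph{Dini} if $\int_0^1\omega(t)\,dt/t<\infty$. Given a Dini modulus $\omega$ and numbers $L\geq1$, $s>0$, let $\K(x,r)$ be the set of Borel functions $k:X\to[0,\infty)$ such that $k\geq1/L$ on $B(x,r)$ and, for all $y,y'\in X$ with $d(y,y')\leq r$,
\begin{align}
k(y)&\leq L\Big(1+\frac{d(x,y)}r\Big)^{-s},\label{e:size}\\
k(y)&\leq L\,k(y')+L\,\omega\Big(\frac{d(y,y')}r\Big)\Big(1+\frac{d(x,y)}r\Big)^{-s}.\label{e:dini}
\end{align}
We write $d\nu/d\mu$ for the density of the absolutely continuous part of $\nu$.

\begin{theorem}\label{thm:kernels}
Let $X$ be doubling with constants $D$ and $Q$, and let $s>Q$. Let $\mu$ and $\nu$ be finite Borel measures on $X$. Then, for every $\lambda>0$,
\begin{equation}\label{e:weak}
\mu\Big(\Big\{x;\ \int k\,d\nu>\lambda\int k\,d\mu\ \text{ for some }k\in\bigcup_{r>0}\K(x,r)\Big\}\Big)\leq\frac C\lambda\,\nu(X),
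\end{equation}
where $C$ depends only on $D,Q,L,s$ and $\omega$. Moreover, for $\mu$-a.e.\ $x$,
\begin{equation}\label{e:limit}
\lim_{r\to0}\ \sup_{k\in\K(x,r)}\left|\frac{\int k\,d\nu}{\int k\,d\mu}-\frac{d\nu}{d\mu}(x)\right|=0 .
\end{equation}
\end{theorem}

On graded groups this gives a left-invariant and homogeneous differentiation theorem, with no restriction on the step or on the brackets between layers.

\begin{corollary}\label{cor:graded}
Let $G$ be a graded group with identity $e$ and dilations $(\delta_r)_{r>0}$. Let $\varphi:G\to[0,\infty)$ be compactly supported and Dini continuous in exponential coordinates, with $\varphi(e)>0$. For all Radon measures $\mu$ and $\nu$ on $G$,
\[
\lim_{r\to0}\frac{\int\varphi(\delta_{1/r}(x^{-1}y))\,d\nu(y)}{\int\varphi(\delta_{1/r}(x^{-1}y))\,d\mu(y)}=\frac{d\nu}{d\mu}(x)\qquad\text{for $\mu$-a.e.\ }x .
\]
\end{corollary}

There is also a canonical choice of kernel. The standard Gaussian and H\"older estimates assumed below are recalled in Section~\ref{subsec:heat}. They hold for sub-Laplacians on all stratified groups, and for uniformly elliptic operators in divergence form with measurable coefficients.

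\begin{corollary}[Relative Fatou theorem]\label{cor:heat}
Let $p_t$ satisfy \eqref{e:H1} and \eqref{e:H2}, and set $P_t\mu(z):=\int p_t(z,y)\,d\mu(y)$. Let $\mu$ and $\nu$ be Borel measures with $P_1(\mu+\nu)(x_0)<\infty$ for some $x_0$. For $\mu$-a.e.\ $x$ and every $a>0$,
\[
\frac{P_t\nu(z)}{P_t\mu(z)}\longrightarrow\frac{d\nu}{d\mu}(x)\qquad\text{as }t\to0\text{ with }d(z,x)\leq a\sqrt t .
\]
\end{corollary}

The Dini condition is exactly what sub-Riemannian geometry requires. As in \cite{LR}, a sub-Riemannian manifold is connected and carries a smooth bracket generating distribution whose rank is constant and smaller than the dimension. To each modulus $\omega$ we attach a notion of $\omega$-\emph{thin} and $\omega$-\emph{thick} sets of radii, see Definition~\ref{def:thick}. For $\omega(t)=\min(t,1)$, thin means of finite logarithmic measure. For $\omega\equiv1$, it means bounded away from $0$. We say that a profile $\varphi:[0,\infty)\to[0,1]$ \emph{differentiates} $\mu$ if, for every $f\in L^1_{\rm loc}(\mu)$,
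\[
\lim_{r\to0}\frac{\int\varphi(d(x,y)/r)\,f(y)\,d\mu(y)}{\int\varphi(d(x,y)/r)\,d\mu(y)}=f(x)\qquad\text{for $\mu$-a.e.\ }x .
\]

\begin{theorem}\label{thm:sharp}
Let $M$ be a sub-Riemannian manifold equipped with its sub-Riemannian distance.
\begin{enumerate}
\item[(i)] Let $\omega$ be a concave modulus. If $\omega$ is Dini, both parts of Theorem~\ref{thm:balls} hold on $M$ with $\omega$-thick and $\omega$-thin sets in place of sets of infinite and finite logarithmic measure. If $\omega$ is not Dini, both fail for some compactly supported probability measure.
\item[(ii)] Let $\varphi$ be a nonincreasing profile with bounded support that is positive on a neighborhood of $0$. Then $\varphi$ differentiates every locally finite Borel measure on $M$ if and only if there are $C\geq1$ and a Dini modulus $\omega$ such that
\begin{equation}\label{e:profile}
\varphi(t)\leq C\varphi((1+\delta)t)+\omega(\delta)\qquad\text{for all }t>0,\ 0<\delta\leq1 .
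\end{equation}
\end{enumerate}
\end{theorem}

For example, the profile that equals $(1-\log(1-t))^{-a}$ on $[0,1)$ and $0$ elsewhere differentiates all measures on $M$ precisely when $a>1$. The negative theorem of \cite{LR} on sub-Riemannian manifolds is the case $\omega\equiv1$ of (i), or the case $\varphi=\mathbf 1_{[0,1]}$ of (ii).

The hypothesis on the space is optimal as well. Preiss \cite{Pre} characterized the spaces on which balls differentiate all measures, by a condition that is not stable under biLipschitz changes of distance. The following theorem is a stable counterpart of his result.

\begin{theorem}\label{thm:characterization}
For a complete separable metric space $(X,d)$ the following are equivalent, where $d'$ ranges over all distances biLipschitz equivalent to $d$ and $\mu$ over all locally finite Borel measures.
\begin{enumerate}
\item[(a)] $X$ is $\sigma$-doubling.
\item[(b)] Part {\rm(i)} of Theorem~\ref{thm:balls} holds on $(X,d')$ for all $d'$ and $\mu$.
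\item[(c)] Part {\rm(ii)} of Theorem~\ref{thm:balls} holds on $(X,d')$ for all $d'$ and $\mu$.
\item[(d)] The profile $(1-t)_+$ differentiates $\mu$ on $(X,d')$ for all $d'$ and $\mu$.
\end{enumerate}
\end{theorem}

Let us compare these statements with earlier work, part of which is surveyed in \cite{Rig2}. For an arbitrary measure on a doubling space, ball averages were known to converge in measure \cite{AQ}. They were also known to converge almost everywhere along the radii at which the measure happens to be doubling. This device is used by Tolsa \cite{Tol} in $\R^n$, by Hyt\"onen \cite{Hyt} in doubling spaces, and in \cite[Appendix~A]{DMMPR} for Carnot groups. It discards all radii at which $\mu(B(x,r))$ grows quickly, and these may well have infinite logarithmic measure. In the ergodic setting, Hochman \cite{Hoc} proved convergence in density for ratio averages on groups of polynomial growth. In $\R^n$, the covering theorems of Besicovitch and Morse \cite{Mor} handle kernels with suitably convex level sets. The relative Fatou theorem for the Gauss kernel, with normal approach, is due to Doob \cite{Doo}. We do not know of an earlier version of Theorem~\ref{thm:kernels} for general kernels, even in $\R^n$.

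The positive results all come from one covering theorem, Theorem~\ref{thm:cover}, in which balls are replaced by functions. As in Besicovitch's proof, we select from large scales to small ones. The change is in the rule: a point remains eligible as a center as long as the \emph{sum} of the functions selected so far is less than $1$ there. Any point of the space can then be compared with a single selected center, and the errors made at the different scales form the Dini series. The closest antecedent we know is a lemma of Caffarelli and Guti\'errez \cite{CG} on Monge--Amp\`ere sections, where sections shrunk by a factor $1-\eps$ have overlap $O(\log(1/\eps))$. We return from functions to disjoint balls by a random selection, in the spirit of Lindenstrauss \cite{Lin}. The negative results use a quantitative form of Rigot's configurations \cite{Rig}, the reduction to the Heisenberg group from \cite{LR}, and Cantor measures of the kind used by Preiss.

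Section~\ref{sec:prelim} contains definitions and examples. The covering theorems are proved in Section~\ref{sec:cover} and the differentiation theorems in Section~\ref{sec:diff}. Theorem~\ref{thm:sharp} is proved in Section~\ref{sec:subriem} and Theorem~\ref{thm:characterization} in Section~\ref{sec:nondoubling}.

\section{Preliminaries on doubling spaces}\label{sec:prelim}

\subsection{Doubling sets}

Borel measures are extended to arbitrary sets as outer measures. Thus $\mu$ is continuous along increasing sequences of arbitrary sets. For any set $A$, the formula $\mu_A(E):=\mu(A\cap E)$ defines a Borel measure. A $\sigma$-doubling space is separable, so a locally finite Borel measure on it is $\sigma$-finite and is carried by its support.

\begin{example}\label{ex:spaces}
Let $G$ be a graded group. The construction of Hebisch and Sikora \cite{HS}, applied to a power of the grading as in \cite[Section~2.5]{LR}, gives $\beta>0$ and a left-invariant distance $d$ with $d(\delta_rx,\delta_ry)=r^\beta d(x,y)$. This distance is doubling and induces the manifold topology. On each compact set, the Euclidean distance in exponential coordinates is at most $Cd^\gamma$ for some $C,\gamma>0$.

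On a sub-Riemannian manifold, the volume of small balls is locally uniformly doubling \cite{NSW}. Hence compact sets are doubling and the manifold is $\sigma$-doubling.
\end{example}

\begin{lemma}\label{lem:sum}
Let $A\subset X$ be doubling with constants $D$ and $Q$, let $\theta:=s-Q>0$, and set $C_1:=D2^Q/(1-2^{-\theta})$. If the points of a nonempty set $P\subset A$ have mutual distances greater than $r$, then for every $y\in X$,
\[
\sum_{x\in P}\Big(1+\frac{d(x,y)}r\Big)^{-s}\leq C_1\Big(1+\frac{\dist(y,P)}r\Big)^{-\theta}.
\]
\end{lemma}

\begin{proof}
Set $u:=1+\dist(y,P)/r$. For each $m\geq0$, at most $D(2^{m+1}u)^Q$ points of $P$ satisfy $2^mu\leq1+d(x,y)/r<2^{m+1}u$. Each of them contributes at most $(2^mu)^{-s}$. It remains to sum over $m$.
\end{proof}

\subsection{Thick and thin sets of radii}

\begin{definition}[Thick and thin sets]\label{def:thick}
Let $\omega$ be a modulus. A Borel measure $\sigma$ on $[1,2]$ is \emph{$\omega$-admissible} if $\sigma(I)\leq\omega(|I|)$ for every closed interval $I$. For $E\subset[1,2]$ we set
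\[
c_\omega(E):=\sup\{\sigma(K);\ K\subset E\text{ compact},\ \sigma\ \omega\text{-admissible}\}.
\]
A set $R\subset(0,\infty)$ is \emph{$\omega$-thick} if $\sum_{n\geq0}c_\omega(2^nR\cap[1,2])=\infty$. Otherwise it is \emph{$\omega$-thin}.
\end{definition}

Thus $c_\omega$ is Frostman's form of the Hausdorff content with gauge $\omega$. It is monotone, at most $1$, and countably subadditive on Borel sets. Thickness depends only on the part of $R$ near $0$. For $\omega(t)=\min(t,1)$, the restriction of $c_\omega$ to Borel sets is Lebesgue measure, so a Borel set is thin exactly when its logarithmic measure is finite. If $\omega$ is concave and $J\subset[1,2]$ is a nondegenerate closed interval, the uniform measure on $J$ with mass $\omega(|J|)$ is admissible. Hence
\begin{equation}\label{e:interval}
c_\omega(J)\geq\omega(|J|).
\end{equation}

\subsection{Bumps}

\begin{definition}[Bumps]
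Fix $L\geq1$, $s>0$ and a Dini modulus $\omega$. A \emph{bump} with center $x$ and scale $r$ is a Borel function $k:X\to[0,\infty)$ satisfying \eqref{e:size} and \eqref{e:dini}. Its \emph{height} is $h(k):=\inf_{B(x,r)}k$. We set $\Omega:=\sum_{l\geq0}\omega(2^{-l})$, which is finite.
\end{definition}

The zero function is a bump, and $\K(x,r)$ is the set of bumps of height at least $1/L$. It is important that bumps of small height are allowed.

\begin{remark}\label{rmk:dyadic}
Let $r'\in(r/2,r]$. A bump of scale $r$ is also a bump of scale $r'$, with $2^sL$ in place of $L$, and its height does not decrease. We may therefore work with dyadic scales.
\end{remark}

\begin{example}[Averages of balls]\label{ex:average}
Let $\sigma$ be $\omega$-admissible and set
\[
k(y):=\sigma(\{t;\ d(x,y)\leq tr\})=\int\mathbf 1_{B(x,tr)}(y)\,d\sigma(t).
\]
Then $0\leq k\leq1$, $k=0$ outside $B(x,2r)$, and $|k(y)-k(y')|\leq\omega(d(y,y')/r)$. So, for any $s>0$ and with $L=3^s$, the function $k$ is a bump with center $x$, scale $r$ and height $\sigma([1,2])$.
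\end{example}

\section{Covering theorems}\label{sec:cover}

\subsection{BCP for bumps}

In this section $X$ is an arbitrary metric space. Only the set of centers has to be doubling.

\begin{theorem}\label{thm:cover}
Let $A\subset X$ be doubling with constants $D$ and $Q$, and let $\theta:=s-Q>0$. Let $n_0\in\Z$. For every $x\in A$ and $n\geq n_0$, let $k_{x,n}$ be a bump with center $x$, scale $2^{-n}$ and height $h_n(x)$. Then there are countable sets $P_n\subset A$, where the points of $P_n$ have mutual distances greater than $2^{-n}$, such that $S:=\sum_{n\geq n_0}\sum_{x\in P_n}k_{x,n}$ satisfies
\begin{align}
S(x)&\geq\min\Big\{1,\ \frac12\sum_{n\geq n_0}h_n(x)\Big\}&&\text{for }x\in A,\label{e:lower}\\
S(y)&\leq C_2&&\text{for }y\in X,\label{e:upper}\\
S(y)&\leq C_2\big(2^{n_0}\dist(y,A)\big)^{-\theta}&&\text{for }y\notin\overline A.\label{e:tail}
\end{align}
Here $C_2:=L+LC_1\big(\Omega+(1-2^{-\theta})^{-1}\big)$.
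\end{theorem}

\begin{proof}
We choose the sets $P_n$ by induction, and we write $S_n:=\sum_{x\in P_n}k_{x,n}$. Suppose that $P_m$ has been chosen for $n_0\leq m<n$, and set
\begin{equation}\label{e:active}
A_n:=\Big\{x\in A;\ h_n(x)>0\ \text{ and }\sum_{n_0\leq m<n}S_m(x)<1\Big\}.
\end{equation}
Heights are at most $L$. For $j=0,1,2,\dots$ in turn, choose a maximal subset of
\[
\{x\in A_n;\ 2^{-j-1}L<h_n(x)\leq2^{-j}L\}
\]
whose points are at distance greater than $2^{-n}$ from each other and from the points chosen for smaller $j$. Let $P_n$ be the union of these subsets. It is countable because $A$ is doubling.

By maximality, every $x\in A_n$ lies in $B(x',2^{-n})$ for some $x'\in P_n$ with $h_n(x')\geq h_n(x)/2$. Therefore $S_n(x)\geq h_n(x)/2$ on $A_n$. If $x\in A$ and $S(x)<1$, then $x\in A_n$ whenever $h_n(x)>0$. This proves \eqref{e:lower}. Inequality \eqref{e:tail} follows from \eqref{e:size} and Lemma~\ref{lem:sum}, summed over $n\geq n_0$.

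To prove \eqref{e:upper}, fix $y\in X$ and a nonempty finite family of selected bumps $k_i$, with centers $x_i$ and scales $r_i$. Choose an index $i_*$ that minimizes $\max\{r_i,d(y,x_i)\}$, and call the minimum $\rho$.

We first consider a dyadic scale $r\leq\rho$. We claim that
\begin{equation}\label{e:small}
\sum_{i;\ r_i=r}k_i(y)\leq LC_1(r/\rho)^\theta .
\end{equation}
If $r=\rho$, this follows at once from \eqref{e:size} and Lemma~\ref{lem:sum}. If $r<\rho$, the minimality of $\rho$ forces $d(y,x_i)\geq\rho$ whenever $r_i=r$, and the same lemma applies. So the scales $r\leq\rho$ contribute at most $LC_1/(1-2^{-\theta})$ in total.

Next let $r>\rho$. Since $d(y,x_{i_*})\leq\rho<r$, we may use \eqref{e:dini} with $y'=x_{i_*}$. Together with Lemma~\ref{lem:sum} it gives
\[
\sum_{i;\ r_i=r}k_i(y)\leq L\sum_{i;\ r_i=r}k_i(x_{i_*})+LC_1\,\omega(\rho/r).
\]
All these scales are larger than $r_{i_*}$, so the corresponding bumps were selected before $k_{i_*}$. By \eqref{e:active}, the sum of their values at $x_{i_*}$ is less than $1$. Also $\sum_{r>\rho}\omega(\rho/r)\leq\Omega$. So the scales $r>\rho$ contribute at most $L+LC_1\Omega$. Since the finite family was arbitrary, \eqref{e:upper} follows.
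\end{proof}

\subsection{Disjoint families of balls}

The next theorem contains part (i) of Theorem~\ref{thm:balls}.

\begin{theorem}\label{thm:vitali}
Let $X$ be $\sigma$-doubling, let $\mu$ be a locally finite Borel measure on $X$, and let $\omega$ be a Dini modulus. Let $A\subset X$ and let $\mathcal B$ be a family of balls such that $R(x):=\{r;\ B(x,r)\in\mathcal B\}$ is $\omega$-thick for every $x\in A$. Then a countable disjoint subfamily of $\mathcal B$ covers $\mu$-almost all of $A$.
\end{theorem}

We begin by covering a fixed proportion of $A$.

\begin{lemma}\label{lem:proportion}
Assume in addition that $\mu$ is finite and that $A$ is doubling with constants $D$ and $Q$. Let $U\supset A$ be open. Then there are finitely many disjoint balls of $\mathcal B$, contained in $U$, whose union $W$ satisfies $\mu(A\setminus W)\leq(1-c)\mu(A)$. Here $c>0$ depends only on $D$, $Q$ and $\omega$.
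\end{lemma}

\begin{proof}
We may assume that $\mu(A)>0$. Let $x\in A$ and $n\geq0$. If $2^{1-n}<\dist(x,X\setminus U)$, choose an admissible measure $\sigma_{x,n}$ carried by a compact subset of $2^nR(x)\cap[1,2]$, with mass at least $\frac12c_\omega(2^nR(x)\cap[1,2])$. Otherwise set $\sigma_{x,n}:=0$. Let $k_{x,n}$ be the associated bump of scale $2^{-n}$ from Example~\ref{ex:average}, with $s=Q+1$. For each $x$ the sum of the heights is infinite. Theorem~\ref{thm:cover} selects bumps $k_i$, with centers $x_i$, scales $r_i$ and measures $\sigma_i$, such that $\mathbf 1_A\leq S=\sum_ik_i\leq C_2$.

Set $C_3:=C_2+4^QD(1+\Omega)$ and $\eps:=1/(2C_3)$. Independently for each $i$, we \emph{draw} the index $i$ with probability $\eps\sigma_i([1,2])$. If $i$ is drawn, we pick $t_i$ according to the normalized measure $\sigma_i$ and set $B_i:=B(x_i,t_ir_i)$. Otherwise we set $B_i:=\emptyset$. Almost surely, every drawn ball belongs to $\mathcal B$ and lies in $U$. Moreover,
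\begin{equation}\label{e:mean}
\mathbb E\,\mu_A(B_i)=\eps\int k_i\,d\mu_A .
\end{equation}

Let $G_i$ be the event that $d(x_i,x_j)>t_jr_j+2r_i$ for every drawn index $j\neq i$ with $r_j\geq r_i$. This event is independent of $B_i$. The probability that a given $j$ violates it is
\[
\eps\,\sigma_j\big(\{t;\ tr_j\geq d(x_i,x_j)-2r_i\}\big)\leq\eps\big(k_j(x_i)+\omega(2r_i/r_j)\big).
\]
This probability vanishes unless $d(x_i,x_j)\leq4r_j$, and at each scale at most $4^QD$ indices $j$ satisfy that inequality. Hence $G_i$ fails with probability at most
\[
\eps\Big(S(x_i)+4^QD\sum_{l\geq0}\omega(2^{1-l})\Big)\leq\eps C_3=\frac12 .
\]

The balls $B_i$ for which $G_i$ occurs are pairwise disjoint. By \eqref{e:mean} and independence,
\[
\mathbb E\sum_i\mathbf 1_{G_i}\,\mu_A(B_i)\geq\frac\eps2\int S\,d\mu_A\geq\frac\eps2\,\mu(A).
\]
So, for some outcome, finitely many of these balls have total $\mu_A$-measure at least $\eps\mu(A)/4$. The lemma follows with $c=\eps/4$.
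\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:vitali}]
Replacing $\mu$ by a finite measure with the same null sets, we may assume that it is finite. Write $X=\bigcup_mX_m$ with each $X_m$ doubling, and let $(m_j)$ be a sequence that takes every value infinitely often.

At step $j$, let $U$ be the complement of the finitely many balls chosen so far. Apply Lemma~\ref{lem:proportion} to $A\cap X_{m_j}\cap U$, add the resulting balls, and update $U$. Repeat this until the uncovered part of $A\cap X_{m_j}$ has measure less than $1/j$. Finitely many repetitions suffice, because $c$ depends only on $X_{m_j}$ and $\omega$. The balls chosen in all the steps are disjoint and cover almost all of each set $A\cap X_m$.
\end{proof}

\section{Differentiation of measures}\label{sec:diff}

\subsection{Summability of the bad scales}

Let $\mu$ be a finite Borel measure and $\nu$ a finite signed Borel measure on $X$. Let $\nu=f\mu+\nu_s$ be the Lebesgue decomposition, with $f$ Borel and real valued. For $x\in X$ we consider the measure
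\[
\Delta_x:=|f-f(x)|\,\mu+|\nu_s| .
\]

\begin{proposition}\label{prop:summable}
Let $A\subset X$ be doubling with constants $D$ and $Q$, and let $s>Q$. The following holds for $\mu$-a.e.\ $x\in A$. If $\lambda>0$ and if $k_n$, $n\geq0$, are bumps with center $x$ and scale $2^{-n}$ such that $\int k_n\,d\Delta_x\geq\lambda\int k_n\,d\mu$ for every $n$, then $\sum_nh(k_n)<\infty$.
\end{proposition}

\begin{proof}
Let $Y$ be a Borel set with $\mu(X\setminus Y)=|\nu_s|(Y)=0$. Fix rational numbers $\lambda>0$ and $a<b<a+\lambda/2$, and set
\[
Z:=\{x\in Y;\ a\leq f(x)\leq b\},\qquad\eta:=\dist(f,[a,b])\,\mu+|\nu_s| .
\]
Then $\eta$ is finite, $\eta(Z)=0$, and $\Delta_x\leq\eta+\frac\lambda2\mu$ for $x\in Z$. Let $A'$ be the set of points of $A\cap Z$ at which the conclusion fails for this $\lambda$. It is enough to show that $\mu(A')=0$.

Each $x\in A'$ is the center of bumps $k_{x,n}$ whose heights have infinite sum and which satisfy $\int k_{x,n}\,d\eta\geq\frac\lambda2\int k_{x,n}\,d\mu$. Given $\eps>0$, choose an open set $U\supset Z$ with $\eta(U)<\eps$. Set $A'_m:=\{x\in A';\ \dist(x,X\setminus U)\geq1/m\}$. We apply Theorem~\ref{thm:cover} to $A'_m$ and to the bumps with $n\geq n_0$. This gives
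\[
\mu(A'_m)\leq\int S\,d\mu\leq\frac2\lambda\int S\,d\eta\leq\frac{2C_2}\lambda\Big(\eps+(m2^{-n_0})^\theta\,\eta(X)\Big).
\]
Now let $n_0\to\infty$, then $m\to\infty$, and then $\eps\to0$.
\end{proof}

\subsection{Differentiation along balls}

The next theorem contains part (ii) of Theorem~\ref{thm:balls}.

\begin{theorem}\label{thm:thin}
Let $X$ be $\sigma$-doubling and let $\omega$ be a Dini modulus. Let $\mu$ and $\nu=f\mu+\nu_s$ be locally finite Borel measures, where $\nu$ may be signed. For $\mu$-a.e.\ $x$ there is an $\omega$-thin Borel set $E_x$ such that
\[
\lim_{r\to0,\ r\notin E_x}\frac{\Delta_x(B(x,r))}{\mu(B(x,r))}=0 .
\]
\end{theorem}

\begin{proof}
The statement is local, and $X$ is covered by countably many open sets on which $\mu$ and $|\nu|$ are finite. So we may assume that both measures are finite. It is enough to treat the points $x$ in the support of $\mu$ that lie in a given doubling set $A$ and satisfy the conclusion of Proposition~\ref{prop:summable}, with $s=Q+1$ and $L=3^s$.

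For $j\geq1$, the set $E_j:=\{r;\ \Delta_x(B(x,r))>\mu(B(x,r))/j\}$ is Borel. For each $n$ choose an admissible measure carried by $2^nE_j\cap[1,2]$, with mass at least $\frac12c_\omega(2^nE_j\cap[1,2])$. By Fubini's theorem, the associated bump $k_n$ from Example~\ref{ex:average} satisfies $\int k_n\,d\Delta_x\geq\frac1j\int k_n\,d\mu$. Hence the heights are summable, and $E_j$ is $\omega$-thin.

Choose $n_j$ such that $\sum_{n\geq n_j}c_\omega(2^nE_j\cap[1,2])<2^{-j}$. By subadditivity, the set $E_x:=\bigcup_jE_j\cap(0,2^{-n_j})$ is $\omega$-thin. For $r<2^{-n_j}$ outside $E_x$, the ratio in the statement is at most $1/j$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:sequence}]
For $\mu$-a.e.\ $x$, the Lebesgue measures of the sets $2^nE_x\cap[1,2]$ are summable. By the Borel--Cantelli lemma, almost every $t\in[1,2]$ satisfies $t2^{-n}\notin E_x$ for all large $n$. The set of pairs $(x,t)$ for which the averages tend to $0$ is measurable, so Fubini's theorem applies.
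\end{proof}

\subsection{Differentiation along kernels}

\begin{proof}[Proof of Theorem~\ref{thm:kernels}]
Let $A_R$ be the set in \eqref{e:weak} with the additional requirement $r\leq R$, and take $n_0$ with $2^{-n_0}\geq R$. By Remark~\ref{rmk:dyadic}, each $x\in A_R$ is the center of a bump $k$ of some scale $2^{-n}$, $n\geq n_0$, with $h(k)\geq1/L$ and $\int k\,d\nu>\lambda\int k\,d\mu$. We assign to $x$ this bump, and the zero function at all other scales. Theorem~\ref{thm:cover}, with $2^sL$ in place of $L$, gives $S\geq1/(2L)$ on $A_R$. Therefore
\[
\mu(A_R)\leq2L\int S\,d\mu\leq\frac{2L}\lambda\int S\,d\nu\leq\frac{2LC_2}\lambda\,\nu(X).
\]
Letting $R\to\infty$ proves \eqref{e:weak}.

Let $x$ be in the support of $\mu$. The absolute value in \eqref{e:limit} is at most $\int k\,d\Delta_x/\int k\,d\mu$. If \eqref{e:limit} fails at $x$, there is $\lambda>0$ such that, at infinitely many dyadic scales, some bump of height at least $1/L$ satisfies $\int k\,d\Delta_x\geq\lambda\int k\,d\mu$. By Proposition~\ref{prop:summable}, such points form a null set.
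\end{proof}

\begin{remark}\label{rmk:local}
Suppose that we restrict $\K(x,r)$ to the functions that vanish outside $B(x,Lr)$. Then \eqref{e:limit} holds on every $\sigma$-doubling space and for all locally finite measures, with $\nu$ possibly signed. Indeed, for such functions the exponent $s$ can be changed at will by enlarging $L$. We may then restrict the measures to an open set on which they are finite, and apply Proposition~\ref{prop:summable} to each doubling piece as above.
\end{remark}

\begin{proof}[Proof of Corollary~\ref{cor:graded}]
Let $d$, $\beta$ and $\gamma$ be as in Example~\ref{ex:spaces}. Choose $c\in(0,1]$ such that $\varphi\geq\varphi(e)/2$ on $B(e,c)$. The function $\varphi$ is Dini continuous with respect to $d$, because $t\mapsto\omega(Ct^\gamma)$ is Dini whenever $\omega$ is. By left-invariance and homogeneity, $y\mapsto\varphi(\delta_{1/r}(x^{-1}y))$ belongs to $\K(x,cr^\beta)$ and vanishes outside $B(x,Lcr^\beta)$, for some $L$ and some Dini modulus that do not depend on $x$ and $r$. Remark~\ref{rmk:local} applies.
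\end{proof}

\subsection{Heat kernels}\label{subsec:heat}

Let $X$ carry a doubling measure, and let $V(x,r)\in(0,\infty)$ be the measure of $B(x,r)$. In particular $X$ is a doubling space. Let $p_t(x,y)$, $0<t\leq1$, be continuous functions. We assume that there are $b\geq1$ and $\alpha\in(0,1]$ such that, whenever $d(y,y')\leq\sqrt t$,
\begin{gather}
b^{-1}e^{-b\,d(x,y)^2/t}\leq V(x,\sqrt t)\,p_t(x,y)\leq b\,e^{-d(x,y)^2/(bt)},\label{e:H1}\\
V(x,\sqrt t)\,|p_t(x,y)-p_t(x,y')|\leq b\,\big(d(y,y')/\sqrt t\big)^\alpha.\label{e:H2}
\end{gather}
These estimates hold for the heat kernel whenever the scale-invariant parabolic Harnack inequality holds, see \cite[Chapter~5]{SC} and \cite{Stu}. The constants in the two exponentials of \eqref{e:H1} differ, so $p_t$ need not be comparable to any radial kernel.

\begin{proof}[Proof of Corollary~\ref{cor:heat}]
It is enough to consider one integer $a$. Set $r:=\sqrt t$ and, for $d(z,x)\leq ar$, set $k(y):=V(x,r)\,p_t(z,y)$. Since $V(x,r)$ and $V(z,r)$ are comparable, \eqref{e:H1} gives a constant $L$ such that
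\[
k\geq1/L\ \text{ on }B(x,r),\qquad k(y)\leq Le^{-d(x,y)^2/(2bt)}\ \text{ for all }y .
\]
If $d(y,y')=\delta r\leq r$, then \eqref{e:H2} gives, after enlarging $L$,
\[
k(y)-k(y')\leq\min\{k(y),L\delta^\alpha\}\leq(Lk(y))^{1/2}\delta^{\alpha/2}.
\]
So, enlarging $L$ again, $k\in\K(x,r)$ with $s=Q+1$ and $\omega(\delta)=\min(\delta^{\alpha/2},1)$.

By assumption and \eqref{e:H1}, the function $e^{-b\,d(x_0,\cdot)^2}$ is integrable for $\mu+\nu$. Fix $R>0$ and set $O:=B(x_0,R+1)$. Theorem~\ref{thm:kernels} applies to the restrictions of $\mu$ and $\nu$ to $O$. It shows that $\int_Ok\,d\nu/\int_Ok\,d\mu$ tends to $\frac{d\nu}{d\mu}(x)$, uniformly in $z$, for $\mu$-a.e.\ $x\in B(x_0,R)$.

It remains to see that $X\setminus O$ is negligible. For $x\in B(x_0,R)$ and $y\notin O$ we have $d(x,y)\geq1$ and $d(x,y)\geq d(x_0,y)/(R+1)$. Hence
\[
\int_{X\setminus O}k\,d(\mu+\nu)=O(e^{-1/(4bt)})\qquad\text{as }t\to0 .
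\]
On the other hand, $B(x_0,R)$ is covered by $O(2^{nQ})$ sets of diameter at most $2^{-n}$. So the points $x\in B(x_0,R)$ with $\mu(B(x,2^{-n}))\leq2^{-n(Q+1)}$ form a set of measure $O(2^{-n})$. By the Borel--Cantelli lemma, for $\mu$-a.e.\ $x\in B(x_0,R)$ and all small $t$,
\[
\int_Ok\,d\mu\geq\mu(B(x,r))/L\geq(r/2)^{Q+1}/L .
\]
This is much larger than $e^{-1/(4bt)}$, which concludes the proof.
\end{proof}

\section{Sub-Riemannian distances}\label{sec:subriem}

\subsection{Cantor measures}\label{subsec:cantor}

All our counterexamples have the following form. For each $n\geq1$, let $(p_{n,0},\dots,p_{n,N_n})$ be a probability vector with positive entries and $N_n\geq1$, and assume that $\sum_np_{n,0}<\infty$. Consider the finite words $w=l_1\cdots l_n$ with $0\leq l_j\leq N_j$. Suppose that balls $U_w$ are given such that $U_\emptyset$ is complete, the \emph{children} $U_{wl}$ of $U_w$ are disjoint subsets of $U_w$, and the radii tend to $0$ uniformly with the length of $w$.

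Each infinite word determines a point, and distinct words determine distinct points. Let $\mu$ be the law of this point when the digits are independent and $l_n$ has distribution $(p_{n,l})_l$. Let $F$ be the compact set of points with no digit equal to $0$, and let $f:=\mathbf 1_{X\setminus F}$. For $w$ of length $n-1$ we have
\begin{equation}\label{e:cantor}
\mu(U_{wl})=p_{n,l}\,\mu(U_w),\qquad f=1\text{ on }U_{w0},\qquad\mu(F)=\prod_j(1-p_{j,0})>0 .
\end{equation}

\begin{lemma}\label{lem:bothfail}
Let $\omega$ be a modulus. Suppose that, for $\mu$-a.e.\ $x\in F$, the set of radii $r$ such that $\mu(B(x,r)\setminus F)\geq\frac12\mu(B(x,r))$ is $\omega$-thick. Then the conclusions of Theorems~\ref{thm:vitali} and~\ref{thm:thin} both fail for $\mu$ and $\omega$.
\end{lemma}

\begin{proof}
At these points $f(x)=0$, while the average of $f$ is at least $1/2$ for a thick set of radii. So the conclusion of Theorem~\ref{thm:thin} fails for $\nu=f\mu$.

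Next choose an open set $U\supset F$ with $\mu(U\setminus F)<\mu(F)/2$. The balls $B\subset U$ with $\mu(B\setminus F)\geq\frac12\mu(B)$ have a thick set of radii at almost every point of $F$. Any disjoint family of such balls has total measure at most $2\mu(U\setminus F)<\mu(F)$. So it cannot cover almost all of $F$.
\end{proof}

\subsection{Besicovitch families with exponential margins}

\begin{definition}[Chains]
Let $q\in(0,1)$. Distinct points $x_0,\dots,x_N$ form a \emph{$q$-chain} if
\[
d(x_l,x_j)>(1+q^l)\,d(x_l,x_0)\qquad\text{for all distinct }l,j\in\{1,\dots,N\}.
\]
\end{definition}

We use three known facts.

(A) In the sub-Riemannian Heisenberg group $\HH^1$, the horizontal lift of a circular arc that is shorter than a full circle is length minimizing. The distance from the origin is smooth away from the vertical axis. See \cite{Mon}.

(B) Every sub-Riemannian Carnot group of step at least $2$ admits a submetry onto a sub-Riemannian Heisenberg group $\HH^n$, and the latter contains an isometric copy of $\HH^1$. This is proved in \cite[Section~7.1]{LR}. Recall that a submetry is a surjection $\pi$ with $\pi(B(x,r))=B(\pi(x),r)$ for all $x$ and $r$.

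(C) The regular points of a sub-Riemannian manifold $M$ form a dense open set. At such a point $z$, the spaces $(M,d/\lambda,z)$ converge as $\lambda\to0$, in the pointed Gromov--Hausdorff sense, to a sub-Riemannian Carnot group of step at least $2$. See \cite{Mit,Bel}.

\begin{lemma}\label{lem:chains}
There is $q\in(0,1)$ with the following property. Let $z$ be a regular point of a sub-Riemannian manifold, let $\rho,\tau>0$, and let $N\geq1$. Then there are disjoint balls $U_0,\dots,U_N\subset B(z,\rho/2)$, with radii at most $\rho/2$, and numbers $a_1,\dots,a_N\in(0,\tau)$ such that, for $l\geq1$ and $x\in U_l$,
\begin{equation}\label{e:margin}
\begin{aligned}
d(x,y)&\leq a_l&&\text{for }y\in U_0\cup U_l,\\
d(x,y)&\geq(1+q^l)a_l&&\text{for }y\in U_j,\ j\notin\{0,l\}.
\end{aligned}
\end{equation}
\end{lemma}

\begin{proof}
We start in $\HH^1$, in exponential coordinates $(u,v,\zeta)$. Let $\gamma:[0,1]\to\HH^1$ be the horizontal lift, starting at the origin, of the unit speed arc $\kappa^{-1}(\sin\kappa t,1-\cos\kappa t)$ with $\kappa=3\pi/2$. Set $p:=\gamma(1)$. By (A), the function $g:=d(p,\cdot)$ is smooth near the origin and $g(\gamma(t))=1-t$. Hence $\partial_ug(0)=-1$. Since the horizontal gradient of $g$ has norm at most $1$, we get $\partial_vg(0)=0$. The first coordinate of $p$ is $-2/(3\pi)$, so
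\[
d(p,\delta_\lambda p)=1+\frac{2\lambda}{3\pi}+O(\lambda^2).
\]
As $2/(3\pi)>1/5$, we can fix $q\leq1/10$ such that $d(p,\delta_\lambda p)\geq1+\lambda/5$ for $0<\lambda\leq q$.

Set $x_0:=0$ and $x_l:=\delta_{q^{-l}}p$ for $1\leq l\leq N$. Then $d(x_l,x_0)=q^{-l}$. For $1\leq j<l$,
\[
d(x_l,x_j)=q^{-l}d(p,\delta_{q^{l-j}}p)\geq q^{-l}+q^{-j}/5\geq q^{-l}+2 .
\]
This is greater than both $q^{-l}+1$ and $q^{-j}+1$, so the points form a $q$-chain.

Chains lift through submetries. Indeed, fix a lift $\tilde x_0$ of $x_0$ and lift each $x_l$ to a point of $B(\tilde x_0,d(x_l,x_0))$. The distances between lifts are at least the distances between their images, so the chain inequalities persist. By (B), every sub-Riemannian Carnot group of step at least $2$ contains a $q$-chain with $N+1$ points.

The chain inequalities are strict, finite in number and invariant under scaling. So, by (C), there are such chains in every neighborhood of $z$. Take one in a sufficiently small neighborhood, let $a_l$ be slightly larger than $d(x_l,x_0)$, and let $U_l$ be a sufficiently small ball centered at $x_l$.
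\end{proof}

\subsection{Necessity of the Dini condition}

In both constructions below, $U_\emptyset$ is a compact ball of radius less than $1$ that consists of regular points. The children of $U_w=B(z_w,\rho_w)$ are given by Lemma~\ref{lem:chains} with $z=z_w$ and $\rho=\rho_w$. We write $a_{wl}$ for the corresponding numbers. Note that $B(x,\rho_w/2)\subset U_w$ whenever $x$ lies in a child of $U_w$.

\begin{proof}[Proof of Theorem~\ref{thm:sharp}\,{\rm(i)}]
If $\omega$ is Dini, we apply Theorems~\ref{thm:vitali} and~\ref{thm:thin}. Assume that it is not. Then $W(N):=\sum_{l=1}^N\omega(q^l)$ tends to infinity, and $W(N)\leq N$. For each $j\geq1$ choose an integer $N$ with $W(N)\geq2^j$ and repeat it $\lceil(N+1)/W(N)\rceil$ times. This produces a sequence $(N_n)$ such that
\begin{equation}\label{e:series}
\sum_n\frac1{N_n+1}<\infty,\qquad\sum_n\frac{W(N_n)}{N_n+1}=\infty .
\end{equation}
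We perform the construction of Section~\ref{subsec:cantor} with $p_{n,l}=1/(N_n+1)$. At each step we take $\tau$ smaller than $\rho_w/4$ and smaller than one eighth of all the numbers $a$ from earlier generations.

Let $x\in F$, and let $x\in U_{wl}$ with $w$ of length $n-1$, so that $l=l_n\geq1$. Consider a radius $r$ in
\[
J_n:=\big[a_{wl},\,(1+q^l/2)\,a_{wl}\big].
\]
By \eqref{e:margin}, the ball $B(x,r)$ lies in $U_w$, contains $U_{w0}\cup U_{wl}$, and misses the other children. By \eqref{e:cantor}, at least half of its mass lies outside $F$.

For a suitable integer $m\geq0$, the set $2^mJ_n\cap[1,2]$ is an interval of length at least $q^l/8$. By \eqref{e:interval} and concavity, its $c_\omega$-content is at least $\omega(q^l)/8$. By the choice of $\tau$, different generations give different integers $m$. So the set of radii in Lemma~\ref{lem:bothfail} is thick as soon as $\sum_n\omega(q^{l_n})=\infty$.

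The random variables $\omega(q^{l_n})\mathbf 1_{\{l_n\geq1\}}$ are independent and take values in $[0,1]$. By \eqref{e:series} the sum of their means is infinite, so their sum is infinite almost surely. Lemma~\ref{lem:bothfail} concludes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}\,{\rm(ii)}]
Rescaling the variable of $\varphi$ affects neither of the two conditions. So we may assume that $\varphi(2)>0$. Fix $T$ such that $\varphi=0$ on $[T,\infty)$.

Assume \eqref{e:profile}, and set $k(y):=\varphi(d(x,y)/r)$. Let $d(y,y')=\delta r$ with $0<\delta\leq1$. If $d(x,y)\leq r$, then $k(y)\leq1\leq k(y')/\varphi(2)$. Otherwise $d(x,y')\leq(1+\delta)\,d(x,y)$, and \eqref{e:profile} gives $k(y)\leq Ck(y')+\omega(\delta)$. Since $k$ vanishes outside $B(x,Tr)$, it belongs to $\K(x,r)$ for a suitable $L$. By Remark~\ref{rmk:local}, $\varphi$ differentiates every locally finite Borel measure.

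Now assume that \eqref{e:profile} fails for all $C$ and all Dini moduli. The function
\[
\omega_C(\delta):=\sup_{t>0}\big(\varphi(t)-C\varphi((1+\delta)t)\big)_+
\]
is a modulus for which \eqref{e:profile} holds. Hence $\sum_{l\geq1}\omega_C(q^l)=\infty$ for every $C\geq1$. In particular all terms of this series are positive.

For generation $n$ we take $C:=2^n$. For each $l\geq1$ we choose $t_l>0$ such that $m_l:=\varphi(t_l)$ satisfies
\[
m_l\geq\tfrac12\omega_C(q^l),\qquad\varphi((1+q^l)t_l)\leq m_l/C .
\]
Let $N_n$ be the least $N$ such that $\sum_{l=1}^Nm_l\geq C$. This sum is then at most $2C$. Set $m_0:=1$, and let $p_{n,l}$ be proportional to $m_l$ for $0\leq l\leq N_n$. Then $p_{n,0}\leq2^{-n}$. We perform the construction of Section~\ref{subsec:cantor}, with $\tau$ so small that $T\tau/t_l<\rho_w/2$ for $1\leq l\leq N_n$.

Let $x\in F\cap U_{wl}$ with $w$ of length $n-1$, and set $r:=a_{wl}/t_l$. The kernel $k=\varphi(d(x,\cdot)/r)$ vanishes outside $U_w$. By \eqref{e:margin}, it is at least $m_l$ on $U_{w0}$, at most $1$ on $U_{wl}$, and at most $m_l/C$ on the other children. Since $\mu(U_{wj})=m_j\,\mu(U_{w0})$, we get
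\[
\int_{U_{w0}}k\,d\mu\geq m_l\,\mu(U_{w0}),\qquad
\int_{M\setminus U_{w0}}k\,d\mu\leq\Big(m_l+2C\,\frac{m_l}C\Big)\mu(U_{w0}).
\]
Therefore $\int kf\,d\mu\geq\frac14\int k\,d\mu$. These radii $r$ tend to $0$ as $n\to\infty$, whereas $f=0$ on $F$ and $\mu(F)>0$. So $\varphi$ does not differentiate $\mu$.
\end{proof}

\section{Spaces that are not \texorpdfstring{$\sigma$}{sigma}-doubling}\label{sec:nondoubling}

This section contains the proof of Theorem~\ref{thm:characterization}. We first locate large, almost equilateral sets.

\begin{lemma}\label{lem:kernel}
Let $X$ be separable and not $\sigma$-doubling. There is a nonempty set $Z\subset X$ with the following property. For every open set $O$ that meets $Z$ and every $N\geq1$, there are $\rho>0$ and points $z_0,\dots,z_N\in Z\cap O$ whose mutual distances lie in $(\rho,4\rho]$.
\end{lemma}

\begin{proof}
The union of all $\sigma$-doubling open subsets of $X$ is $\sigma$-doubling, by the Lindel\"of property. So its complement $Z$ is nonempty. If $O$ is open and meets $Z$, then $Y:=Z\cap O$ is not doubling, since otherwise $O$ would be $\sigma$-doubling.

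Suppose that the conclusion fails for $O$ and $N$. Taking maximal separated sets, we see that the part of $Y$ in any ball of radius $2\rho$ is covered by $N$ balls of radius $\rho$. By iteration, the part of $Y$ in a ball of radius $Rr$, with $R\geq1$, is covered by $(4R)^{\log_2N}$ balls of radius $r/2$. Then $Y$ is doubling, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:characterization}]
Being $\sigma$-doubling is invariant under biLipschitz changes of distance. So (a) implies (b) and (c) by Theorem~\ref{thm:balls}, and it implies (d) by Remark~\ref{rmk:local}. Assume now that (a) fails. We construct one distance and one measure that violate (b), (c) and (d).

We use Section~\ref{subsec:cantor} with $N_n=2^n$ and $p_{n,l}=1/(N_n+1)$, and with balls centered in the set $Z$ of Lemma~\ref{lem:kernel}. Given $U_w=B(z_w,R_w)$, the lemma provides points $z_{wl}\in Z\cap B(z_w,R_w/100)$ whose mutual distances lie in $(\rho_w,4\rho_w]$. Then $\rho_w<R_w/50$. We set $U_{wl}:=B(z_{wl},\rho_w/4)$. These balls are disjoint, and $B(x,10\rho_w)\subset U_w$ for every $x$ in a child of $U_w$.

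For $l\geq1$, consider the $1$-Lipschitz function
\[
\beta_{wl}(y):=\min\big\{\rho_w/4,\ (\rho_w/2-d(y,z_{wl}))_+\big\}.
\]
It equals $\rho_w/4$ on $U_{wl}$, and it vanishes on the other children and outside $U_w$. For fixed $w$, at most one of these functions is nonzero at any given point. Hence the pseudo-distance
\[
e_w(x,y):=\sum_{l\geq1}|\beta_{wl}(x)-\beta_{wl}(y)|
\]
is at most $\min\{2d(x,y),\rho_w/2\}$. It follows that $d':=\max\{d,\,20\sup_we_w\}$ is a distance with $d\leq d'\leq40d$.

Let $x\in U_{wl}$ with $l\geq1$. If $y\in U_{wj}$ with $j\notin\{0,l\}$, then $d'(x,y)\geq20e_w(x,y)=10\rho_w$. If $y\notin U_w$, then $d'(x,y)\geq d(x,y)>10\rho_w$.

We claim that $d'(x,y)\leq5\rho_w$ for $y\in U_{w0}\cup U_{wl}$. Indeed, $d(x,y)\leq5\rho_w$ and $20e_w(x,y)\leq5\rho_w$. If a word $v$ strictly extends $w$, then $20e_v\leq10\rho_v\leq\rho_w$. For every other word $v\neq w$, the functions $\beta_{vj}$ are constant on $U_w$, so $e_v(x,y)=0$. This proves the claim.

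Thus, for $5\rho_w\leq r<10\rho_w$, the ball of $d'$ with center $x$ and radius $r$ agrees with $U_{w0}\cup U_{wl}$ up to a $\mu$-null set. At least half of its mass lies outside $F$. For $x\in F$ this happens in every generation, so these radii have infinite logarithmic measure. By Lemma~\ref{lem:bothfail}, (b) and (c) fail.

Finally, take $r=10\rho_w$. The kernel $(1-d'(x,\cdot)/r)_+$ is at least $1/2$ on $U_{w0}$, at most $1$ on $U_{wl}$, and zero $\mu$-almost everywhere else. The corresponding average of $f$ is at least $1/3$. Hence (d) fails as well.
\end{proof}

\section{Final remarks}

\subsection{Singular parts and vector measures}
Exchanging $\mu$ and $\nu$ in Theorems~\ref{thm:kernels} and~\ref{thm:thin} shows that, for positive $\nu$, the ratios tend to $+\infty$ at $\nu_s$-almost every point, outside a thin set of radii in the case of balls. So the whole Lebesgue decomposition can be read off pointwise. Applied to the components of a vector measure and to its total variation, the same theorems recover its polar decomposition.

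\subsection{Other homogeneous distances}
The positive results hold for every homogeneous distance. The necessity of the Dini condition depends on the distance, through Lemma~\ref{lem:chains}. In step $2$, the distances with BCP constructed in \cite{LR} need no regularity of the profile. In higher step, \cite{LR} shows that the profile $\mathbf 1_{[0,1]}$ always fails. We have not determined the exact threshold for a general homogeneous distance.

\subsection{An open problem}
Theorem~\ref{thm:cover} involves no measure, whereas Theorem~\ref{thm:vitali} leaves a null set uncovered. We do not know whether, under the assumptions of Theorem~\ref{thm:balls}\,(i) and with $X$ doubling, some subfamily of bounded multiplicity always covers all of $A$.

\end{document}
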